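\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\var{\varepsilon}
\def\br{\bar\rho}
\def\fa{\mathfrak a}
\def\fI{\mathfrak I}
\def\cF{\mathcal F}
\def\cQ{\mathcal Q}
\def\cR{\mathcal R}
\def\cX{\mathcal X}
\def\sL{\mathsf L}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\title{\textbf{The hyperbolic-parabolic chemotaxis system for vasculogenesis: stable networks with vacuum and their relaxation limit}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the Euler-type chemotaxis model of vascular network formation near steady states that contain cell-free regions. The pressure is smooth and vanishes quadratically at zero density. In any dimension and for any positive friction, we prove that a steady state with connected support and a physical vacuum boundary is nonlinearly stable if the second variation of its free energy is positive modulo translations. Small compatible perturbations of the same mass, with no symmetry or irrotationality assumption, generate global classical solutions. These converge exponentially, together with their free boundaries, to a translate of the steady state. For quadratic pressure we verify the criterion for radial aggregates in $\mathbb R^d$. We also show that, on a hexagonal torus slightly larger than the critical size, every minimizer of the free energy is a stable connected network with two lacunae per cell. The estimates are uniform in the relaxation parameter. For prepared data they give convergence to the degenerate Keller-Segel model at rate $\var$, globally in time and including the interface.
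\end{abstract}

\section{Introduction}

Endothelial cells scattered on a gel gather into a connected network whose meshes, called lacunae, contain no cells. To describe this first stage of blood vessel formation, Gamba et al.\ \cite{G} proposed the hyperbolic-parabolic chemotaxis system
\begin{equation}\tag{HPC}\label{HPC}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla P(\rho)+\tfrac1\var\rho u=\mu\rho\nabla\phi,\\
&\partial_t\phi-\Delta\phi+b\phi=a\rho .
\end{aligned}\right.
\end{equation}
The unknowns are the cell density $\rho\ge0$, the cell velocity $u$ and the chemoattractant concentration $\phi$. The constants $a,b,\mu,\var$ are positive.

The global theory of classical solutions has been developed away from vacuum. Constant states $\rho_c>0$ were treated by Di Russo and Sepe \cite{DS} and by Liu, Peng and Wang \cite{LPW}. Crin-Barat, He and Shou \cite{CHS} obtained global well-posedness in critical spaces, optimal decay and the relaxation limit under the condition
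\begin{equation}\label{const}
P'(\rho_c)>a\mu\rho_c/b .
\end{equation}
Hong, Peng, Wang and Zhu \cite{HPWZ} proved the stability of positive monotone profiles on a half-line, assuming \eqref{const} at all densities. Networks, however, are expected when \eqref{const} is reversed. The constant state is then unstable \cite{CWW}, and steady states with vacuum appear. They have been constructed in one dimension \cite{BCR,CCW} and in radial symmetry \cite{CKW,HHYZ}. To our knowledge, no steady state of \eqref{HPC} with vacuum was known to be asymptotically stable, even in one dimension.

The boundary of these states is a \emph{physical vacuum}: the squared sound speed vanishes like the distance to it. For the Euler equations, the local theory of this degenerate free boundary problem is due to Coutand and Shkoller \cite{CS} and to Jang and Masmoudi \cite{JM}. Global smooth solutions are known mainly near expanding flows \cite{LZ,HJ}. The closest result is that of Zeng \cite{Z} for damped flows near a flat layer in a prescribed gravity field. It gives global existence and decay of the velocity for $d\le3$, and convergence of the density and of the boundary for $d=1$. For self-attracting fluids, asymptotic stability has been obtained with viscosity \cite{LXZ,CDWZ}, and Lyapunov stability in classes of weak solutions \cite{CCCY}.

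For the relaxation limit one uses the time $\var t$ and the velocity $u/\var$. In the region $\Omega(t)=\{\rho(t)>0\}$, whose boundary moves with the cells, the system becomes
\begin{equation}\tag{${\rm HPC}_\var$}\label{E}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0&&\text{in }\Omega(t),\\
&\var^2(\partial_tu+u\cdot\nabla u)+u+\nabla(h(\rho)-\mu\phi)=0&&\text{in }\Omega(t),\\
&\var\partial_t\phi-\Delta\phi+b\phi=a\rho&&\text{in }\mathbb D.
\end{aligned}\right.
\end{equation}
Here $h(\rho)=\int_0^\rho P'(\tau)\tau^{-1}d\tau$, and $\mathbb D$ is $\mathbb R^d$ or a flat torus. The case $\var=0$ is the degenerate Keller-Segel model. The rate obtained in \cite{CHS}, like the recent large-data results for Euler-Poisson systems \cite{PSX,CJ}, requires a positive lower bound on the density.

The purpose of this paper is to show that \eqref{HPC} supports stable networks. We prove a stability criterion for steady states with vacuum of arbitrary shape. We then exhibit aggregates and networks that satisfy it, and justify the relaxation limit near them.

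Section \ref{s2} contains the statements and the strategy. The stability theorem is proved in Section \ref{s3}. Aggregates and networks are treated in Section \ref{s4}, and the relaxation limit in Section \ref{s5}. The function spaces are described in Section \ref{s6}.

\section{Main results and strategy of proof}\label{s2}

\subsection{Main results}

We assume throughout that
\begin{equation}\label{P}
P\in C^\infty([0,\infty)),\qquad P(0)=P'(0)=0<P''(0),\qquad P'>0\ \text{ on }(0,\infty).
\end{equation}
Then $h$ extends to a smooth function on $\mathbb R$ with $h'>0$. We put $G=(b-\Delta)^{-1}$. Densities are extended by zero outside their domain.

A \emph{pattern} is a steady state $(\br,0,\bar\phi)$ such that $\Omega=\{\br>0\}$ is bounded and connected, $\Gamma=\partial\Omega$ is smooth and nonempty, and
\begin{equation}\label{pat}
\br\in C^\infty(\overline\Omega),\qquad \br=0\ne\nabla\br\ \text{ on }\Gamma,\qquad \bar\phi=aG\br,\qquad h(\br)-\mu\bar\phi=\text{const in }\Omega .
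\end{equation}
The second variation of the free energy at a pattern is
\[
\cQ(r)=\int_\Omega h'(\br)r^2-a\mu\int_\Omega r\,Gr,\qquad r\in L^2(\Omega).
\]
The counterpart of \eqref{const} is the condition
\begin{equation}\tag{S}\label{S}
\cQ(r)>0\quad\text{whenever }\int_\Omega r=0\text{ and }r\notin\operatorname{span}\{\partial_1\br,\dots,\partial_d\br\}.
\end{equation}

We describe nearby states on the fixed domain $\Omega$. Let $\pi$ be the projection onto $\Gamma$ in a collar of $\Gamma$. Fix a smooth field $V$, supported in the collar, with $V=-\nabla\br/|\nabla\br|^2$ on $\Gamma$, and put $Tq=(q\circ\pi)V$. Fix also an extension $\omega\in C_c^\infty(\mathbb D)$ of $\nabla\br|_{\overline\Omega}$. The unknown is $W=(q,U,\Psi)$, where $q,U$ are defined on $\Omega$ and $\Psi$ on $\mathbb D$. We set
\begin{equation}\label{chart}
\begin{gathered}
X=y+Tq,\qquad \varrho=\br+q+Tq\cdot\nabla\br,\qquad \Phi=\bar\phi+\Psi,\\
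(\rho,u,\phi)\big(t,\xi(t)+X(t,y)\big)=(\varrho,U,\Phi)(t,y),\\
\xi(0)=0,\qquad \xi'=c:=-\int_\Omega\varrho\,\omega(X)\det DX\,dy .
\end{gathered}
\end{equation}
Note that $\varrho=0$ on $\Gamma$ for every $q$. Every small smooth perturbation of the pattern and of its boundary corresponds to exactly one small datum $W_0$. Smoothness and Sobolev norms of $\Psi$ are always understood on each side of $\Gamma$ separately.

For $\var>0$, the equations determine the formal time derivatives $W^{(j)}=\partial_t^jW(0)$ from $W_0$. For $\var=0$, they determine $W_0$ and all $W^{(j)}$ from $q_0$. We call the datum \emph{admissible} if $W_0\in\bigcap_nH^n$, $\int\rho_0=\int\br$, and every $\Psi^{(j)}$ is $C^1$ across $\Gamma$.

\begin{theorem}\label{T1}{\rm(Global well-posedness and asymptotic stability)}
Let $d\ge1$ and $\var_*>0$. Assume \eqref{P}, and let $(\br,0,\bar\phi)$ be a pattern satisfying \eqref{S}. There is $\lambda>0$, and for every integer $n\ge d+4$ there are $n',\alpha,C>0$, with the following property. If $\var\in[0,\var_*]$ and the admissible datum satisfies
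\begin{equation}\label{small}
\cX_0:=\sum_{j\le n'}\|W^{(j)}\|_{H^{n'}}\le\alpha,
\end{equation}
then \eqref{E} has a unique global classical solution. It has the form \eqref{chart}, and for some $\xi_\infty\in\mathbb R^d$,
\begin{equation}\label{decay}
\sum_{j\le n}\|\partial_t^jW(t)\|_{H^{n-j}}+|\xi(t)-\xi_\infty|\le C\cX_0e^{-\lambda t},\qquad t\ge0 .
\end{equation}
In particular $\partial\Omega(t)$ remains a physical vacuum boundary diffeomorphic to $\Gamma$, it converges exponentially to $\xi_\infty+\Gamma$, and
\[
\|\rho(t)-\br(\cdot-\xi_\infty)\|_{L^\infty}+\|u(t)\|_{L^\infty(\Omega(t))}+\|\phi(t)-\bar\phi(\cdot-\xi_\infty)\|_{W^{1,\infty}}\le C\cX_0e^{-\lambda t}.
\]
\end{theorem}

\begin{remark}\label{comp}
The conditions on $\Psi^{(j)}$ are necessary for smoothness up to $t=0$. For $\var>0$ they do not restrict $(\rho_0,u_0,\phi_0)$ inside the cell region. Indeed, by the heat equation, the $j$-th condition only prescribes the normal derivatives of $\phi_0$ of orders $2j$ and $2j+1$ on the vacuum side of the boundary. For fixed $\var$, \eqref{small} follows from the smallness of $W_0$ in one Sobolev space. Requiring \eqref{small} uniformly as $\var\to0$ excludes initial layers.
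\end{remark}

For the examples we take the pressure used in \cite{CCW,CKW,HHYZ}:
\begin{equation}\label{quad}
P(\rho)=\tfrac{p_0}2\rho^2,\qquad \chi:=a\mu/p_0>b .
\end{equation}
The inequality $\chi>b$ is exactly the reverse of \eqref{const}.

\begin{theorem}\label{T2}{\rm(Stable aggregates)}
Assume \eqref{quad}. For every $d\ge1$ and every positive mass there is a radially decreasing pattern in $\mathbb R^d$ that satisfies \eqref{S}.
\end{theorem}

Let $\mathbb T_k$ be the two-dimensional hexagonal torus whose dual lattice is generated by vectors $k_1,k_2,k_3$ of length $k$ with $k_1+k_2+k_3=0$. On $\mathbb T_k$, constant states lose their stability when $k$ falls below $\sqrt{\chi-b}$.

\begin{theorem}\label{T3}{\rm(Stable networks)}
Assume \eqref{quad}. There is $k_0\in(0,\sqrt{\chi-b})$ such that the following holds for $k_0<k<\sqrt{\chi-b}$. The free energy $\int_{\mathbb T_k}(\rho^2-\chi\rho\,G\rho)$ attains its minimum among nonnegative densities of any given positive mass. Every minimizer is a pattern satisfying \eqref{S}, and its vacuum set consists of two disjoint, smooth, strictly convex lacunae.
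\end{theorem}

\begin{remark}
Lifted to the plane, the cell region is connected and the lacunae sit near the vertices of a honeycomb. By Theorem \ref{T1}, this network is exponentially stable for every value of the friction. The result concerns the onset of network formation: the lacunae have radius of order $(\chi-b-k^2)^{1/4}$, and the perturbations have the period of the network. Vacuum bubbles on lattices have been studied, for a related first-order model, in \cite{VB}.
\end{remark}

\begin{theorem}\label{T4}{\rm(Relaxation limit)}
In Theorem \ref{T1}, the constants $n',\alpha,C$ can be chosen so that the following also holds. Let $(W^\var,\xi^\var)$ be the solution for some $\var\in(0,\var_*]$, and let $(W^0,\xi^0)$ be the solution for $\var=0$ with the same initial density. Then
\[
e^{\lambda t}\|W^\var(t)-W^0(t)\|_{H^n}+|\xi^\var(t)-\xi^0(t)|\le C\cX_0\,\var,\qquad t\ge0 .
\]
Moreover, there are $n'',\alpha'>0$ such that every smooth $q_0$ with the correct mass and $\|q_0\|_{H^{n''}}\le\alpha'$ can be completed, for each $\var\in(0,\var_*]$, to an admissible datum satisfying \eqref{small}.
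\end{theorem}

\subsection{Strategy of proofs}

Three features separate this problem from the one near constant states. First, the acoustic operator degenerates on a free boundary, across which $\phi$ is not smooth. Second, Lagrangian coordinates would introduce infinitely many neutral relabelling modes. Third, the friction is not assumed large, so it cannot absorb commutators with the variable background.

\textbf{Global well-posedness.} In the coordinates \eqref{chart}, the only neutral modes are mass and translations. Both are turned into damped modes by finite-rank feedback terms. After linearization we use Alinhac's good unknowns \cite{A}. The lowest-order estimate comes from a Lyapunov functional built on $\cQ$. It contains the effective concentration of \cite{CHS} and a cross term in the spirit of \cite{BZ}, here defined through a degenerate elliptic problem.

At higher order, we commute with vector fields tangent to $\Gamma$ and order them by the number of spatial fields. The commutators are then triangular, so they need not be small. Each normal derivative is recovered from two tangential ones, as in characteristic boundary problems \cite{Gu}.

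We solve the linear acoustic system by lifting it to a closed manifold, where it is symmetric hyperbolic. This is a multidimensional form of a device of Carrier and Greenspan \cite{CG} and Makino \cite{Ma}. A Nash-Moser iteration \cite{Mo} on the whole time axis then gives existence and decay together. For earlier uses of this iteration in free boundary gas dynamics, see \cite{Li,Ma,Zh}.

\textbf{Networks.} Near the threshold, minimizers are close to nonnegative first harmonics of maximal $L^2$ norm. A sharp trigonometric inequality identifies these harmonics. Condition \eqref{S} follows from an expansion in the radius of the lacunae.

\textbf{Relaxation limit.} We apply the linear estimates at $\var=0$ to $W^\var-W^0$.

\section{Global well-posedness and asymptotic stability}\label{s3}

We use the notation of Section \ref{s6}. Thus $s$ is the signed distance near $\Gamma$, the letters $Z$ denote $\partial_t$ and vector fields tangent to $\Gamma$, and
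\[
\|f\|_N=\sum_{2i+|\beta|\le N}\|e^{\lambda t}\nabla^iZ^\beta f\|_{L^2_{t,y}} .
\]
We call $2i+|\beta|$ the \emph{weight} of $\nabla^iZ^\beta$. A function is \emph{smooth} if all these norms are finite, and \emph{flat} if extending it by zero to $t<0$ preserves its regularity. The letter $l$ denotes an even integer that depends only on $d$ and is increased finitely many times. Unless stated otherwise, constants do not depend on $\var\in[0,\var_*]$.

\subsection{Reformulation and linearization}

Put $A=(DX)^{-1}$, $J=\det DX$ and
\[
\nabla^X=A^\top\nabla,\qquad \partial_t^X=\partial_t-(X_t+c)\cdot\nabla^X,\qquad \mathfrak m=\int_\Omega(\varrho J-\br).
\]
With $[\,\cdot\,]$ denoting the jump across $\Gamma$, define $\cF(W)$ by
\begin{align*}
\cF_1&=\partial_t^X\varrho+\nabla^X\!\cdot(\varrho U)+\mathfrak m\varrho,\\
\cF_2&=\var^2(\partial^X_t+U\cdot\nabla^X)U+U+\nabla^X(h(\varrho)-\mu\Phi),\\
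\cF_3&=\var\partial_t^X\Phi-\nabla^X\!\cdot\nabla^X\Phi+b\Phi-a\varrho\quad\text{on }\mathbb D\setminus\Gamma,\qquad\quad
\cF_4=([\Phi],[\partial_s\Phi]).
\end{align*}
We have $\cF(0)=0$, since $\int\br\nabla\br=0$. If $\cF_1=0$, then $\mathfrak m'=-\mathfrak m(\mathfrak m+\int\br)$, so $\mathfrak m\equiv0$ for admissible data. The restriction of $\cF_1=0$ to $\Gamma$ says that the boundary moves with the cells. It therefore suffices to solve $\cF(W)=0$.

Assume that $\delta:=\|W\|_l$ is small. We write $\fa$ for any \emph{small coefficient}, that is, a tensor depending on $W$ with $\|\fa\|_N\le C_N\|W\|_{N+l}$ for all $N$. We write $\fI r$ for any finite sum of terms $\mathfrak b\int_\Omega\mathfrak b'r$ in which one of $\mathfrak b,\mathfrak b'$ is a small coefficient, and the other is a small coefficient or a fixed function of $y$ in $\bigcap_nH^n$.

For a variation $\dot W$, the good unknown $Y=(r,v,\psi)$ is
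\[
r=J(\dot\varrho-T\dot q\cdot\nabla^X\varrho),\qquad v=DX^\top(\dot U-T\dot q\cdot\nabla^XU),\qquad \psi=\dot\Phi-T\dot q\cdot\nabla^X\Phi .
\]
On $\Gamma$ we have $r=-J(V\cdot\nabla^X\varrho)\dot q$, and the factor is close to $1$. Hence $r$ determines $T\dot q$, and then $Y$ determines $\dot W$.

\begin{lemma}\label{L1}
One has $\cF'(W)\dot W=(J^{-1}\sL_1Y,A^\top\sL_2Y,\sL_3Y,\sL_4Y)+\mathsf e$, where $\|\mathsf e\|_0\lesssim\|\cF(W)\|_l\|\dot W\|_l$ and
\begin{equation}\label{lin}
\begin{aligned}
\sL_1Y&=D_tr+\dv(\br Kv)+\ell\cdot\nabla\br+m\br+\fa r+\fI r,\\
\sL_2Y&=\var^2D_tv+v+\nabla(\kappa r-\mu\psi)+\fa v+\fI r,\\
\sL_3Y&=\var(\partial_t\psi+\ell\cdot\nabla\bar\phi)+(b-\Delta)\psi-ar+\fa\nabla^{\le2}\psi+\fa r+\fI r,\\
\sL_4Y&=([\psi],[\partial_s\psi]).
\end{aligned}
\end{equation}
Here $\ell=\int_\Omega r\nabla\br$, $m=\int_\Omega r$, $\kappa=h'(\br)+\fa$, and $K=I+\fa$ is symmetric. Moreover $D_t=\partial_t+w\cdot\nabla$, where $w$ is a small coefficient tangent to $\Gamma$. The coefficients of $\nabla^{\le2}\psi$ are regular across $\Gamma$.
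\end{lemma}

\begin{proof}
By the chain rule, for $i\le3$ the variation of $\cF_i$ is the sum of two terms. The first is $T\dot q\cdot\nabla^X\cF_i$, which we put in $\mathsf e$. The second is the linearization in the variable $x=X$, applied to $(r/J,A^\top v,\psi)$. Since $\varrho=0$ on $\Gamma$, we have $\dot{\mathfrak m}=m$ and $\dot c=-\int r\,\omega(X)$. The identity $J\nabla^X\!\cdot f=\dv(JAf)$ then gives the first three lines of \eqref{lin}, with
\[
K=(\varrho/\br)JAA^\top,\qquad \kappa=h'(\varrho)/J,
\]
and with $w_0=A(U-c-X_t)$ in place of $w$.

The field $w=w_0+T(w_0\cdot\nabla\br)$ is tangent to $\Gamma$. On $\Gamma$ we have $\cF_1=w_0\cdot\nabla\varrho$, and $\nabla\varrho$ is a nonzero multiple of $\nabla\br$. So $w-w_0$ is a multiple of $\cF_1\circ\pi$, and its contribution belongs to $\mathsf e$.

Finally, the variation of $\cF_4$ differs from $\sL_4Y$ by terms bilinear in $\nabla^{\le1}T\dot q$ and $[\nabla^{\le2}\Phi]$. These jumps are combinations of tangential derivatives of $\cF_4$ and of $[\partial_s^2\Phi]$. The latter is expressed through $[\cF_3]$ and derivatives of $\cF_4$, again because $\varrho=0$ on $\Gamma$.
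\end{proof}

In the next two subsections, $Y$ is a sufficiently regular flat solution of
\begin{equation}\label{LY}
\sL Y=(F,0),\qquad F=(f_1,f_2,f_3).
\end{equation}
The estimates hold on any interval $(0,t_1)$ with $1\le t_1\le\infty$, with constants independent of $t_1$. Since $w$ is tangent to $\Gamma$, we have $w\cdot\nabla=\sum\fa Z$ and $|\dv(\br w)|\lesssim\delta\br$.

\subsection{Low-order analysis}

\begin{lemma}\label{L2}
If $\lambda>0$ and $\delta$ are small enough, then
\[
\|(r,\sqrt{\br}\,v,\nabla^{\le2}\psi)\|_0\lesssim\|(f_1,\sqrt{\br}f_2,f_3)\|_0 .
\]
\end{lemma}

\begin{proof}
The terms of \eqref{lin} written with $\fa$ or $\fI$ can be moved into $F$ and absorbed at the end, so we omit them. The flat solution of $\var\partial_t\psi_1+(b-\Delta)\psi_1=f_3$ satisfies $\|\nabla^{\le2}\psi_1\|_0\lesssim\|f_3\|_0$ if $\var_*\lambda\le b/2$. Subtracting it from $\psi$ and adding $\mu\nabla\psi_1$ to $f_2$, we may assume $f_3=0$. At a fixed time, let $\|\cdot\|$ be the $L^2$ norm and $\|v\|_{\br}=\|\sqrt{\br}\,v\|$.

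Differentiating \eqref{pat} gives
\begin{equation}\label{ker}
(h'(\br)-a\mu G)\nabla\br=0\quad\text{in }\Omega .
\end{equation}
Since $G$ is compact on $L^2(\Omega)$, condition \eqref{S} makes $\cQ$ coercive on $\{\ell=0,\ m=0\}$. Splitting off from $r$ a constant and a combination of the $\partial_i\br$, we obtain, for some $c_0>0$,
\begin{equation}\label{coer}
\cQ(r)\ge-Cm^2,\qquad \cQ(r)\ge c_0\|r\|^2-C(|\ell|^2+m^2).
\end{equation}
Below, $c_0$ may decrease from line to line.

\emph{Mass and translations.} Test the first equation with $1$ and with $\nabla\br$. The vector $\ell$ is orthogonal to the kernel of the matrix $\int\nabla\br\otimes\nabla\br$. Hence
\begin{equation}\label{ml}
\begin{aligned}
(m^2)'+c_0m^2&\lesssim\delta^2\|r\|^2+\|f_1\|^2,\\
(|\ell|^2)'+c_0|\ell|^2&\lesssim\|v\|_{\br}^2+\delta^2\|r\|^2+\|f_1\|^2 .
\end{aligned}
\end{equation}

\emph{Energy.} Let $\varphi=\psi-aGr$ and
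\[
r^\sharp=\partial_tr+\ell\cdot\nabla\br=f_1-w\cdot\nabla r-\dv(\br Kv)-m\br .
\]
The third equation reads $\var(\partial_t\varphi+aGr^\sharp)+(b-\Delta)\varphi=0$. Define
\[
2\mathcal E=\int_\Omega\big(\kappa r^2-a\mu\,rGr+\var^2\br Kv\cdot v\big)+\frac\mu a\int_{\mathbb D}\big(|\nabla\varphi|^2+b\varphi^2\big).
\]
By \eqref{ker}, the terms of $\mathcal E$ in $r$ and $\varphi$ have time derivative
\[
\int_\Omega(\kappa r-\mu\psi)r^\sharp-\frac{\mu}{a\var}\|(b-\Delta)\varphi\|^2+O(\delta\|r\|^2).
\]
If $\var=0$, then $\varphi=0$ and the middle term is absent. We integrate by parts in the first term; there are no boundary contributions. The resulting term $\int\br Kv\cdot\nabla(\kappa r-\mu\psi)$ cancels against the second equation tested with $\br Kv$. Therefore
\begin{equation}\label{en}
\mathcal E'+c_0\big(\|v\|_{\br}^2+\|\varphi\|_{H^2}^2\big)\lesssim\big(\delta\|r\|+|m|+\|f_1\|\big)\|r\|+m^2+\|f_1\|^2+\|f_2\|_{\br}^2 .
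\end{equation}

\emph{Dissipation of the density.} Since $\Omega$ is connected, the Hardy and Poincar\'e inequalities give $\|\zeta\|\lesssim\|\nabla\zeta\|_{\br}$ when $\int_\Omega\zeta=0$. Put $\tilde r=r-m\br/\!\int\br$. By the Lax-Milgram theorem there is $\vartheta$ of mean zero such that
\[
\int\br\,\nabla\vartheta\cdot\nabla\zeta=\int\tilde r\zeta\quad\text{for all }\zeta,\qquad \|\nabla\vartheta\|_{\br}\lesssim\|r\| .
\]
After pulling back by the flow of $w$, this problem depends differentiably on $t$ in a fixed Hilbert space. Differentiating it, with $D_t\zeta=0$, gives
\[
\int\br\,\nabla D_t\vartheta\cdot\nabla\zeta=\int(D_t\tilde r+\tilde r\dv w)\zeta+O\big(\delta\|r\|\,\|\nabla\zeta\|_{\br}\big).
\]
The first equation now yields $\|\nabla D_t\vartheta\|_{\br}\lesssim\|v\|_{\br}+|\ell|+|m|+\|f_1\|+\delta\|r\|$. Let $\mathcal C=\var^2\int\br\,v\cdot\nabla\vartheta$. By the second equation,
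\[
\mathcal C'=-\int(\kappa r-\mu\psi)\tilde r+\int\br(f_2-v)\cdot\nabla\vartheta+\var^2\!\int\br\,v\cdot\nabla D_t\vartheta+O\big(\delta\|v\|_{\br}\|r\|\big).
\]
The first term equals $-\cQ(r)+O\big((\delta\|r\|+\|\varphi\|)\|r\|+|m|(\|r\|+\|\varphi\|)\big)$. By \eqref{coer},
\begin{equation}\label{cross}
\mathcal C'+c_0\|r\|^2\lesssim\|v\|_{\br}^2+\|\varphi\|^2+|\ell|^2+m^2+\|f_1\|^2+\|f_2\|_{\br}^2 .
\end{equation}

Set $\mathcal L=\mathcal E+\eta|\ell|^2+\eta^2\mathcal C+\eta^{-3}m^2$. We fix $\eta$ small and then take $\delta$ small. By \eqref{coer}, $\mathcal L\sim\|r\|^2+\var^2\|v\|^2_{\br}+\|\varphi\|_{H^1}^2$. By \eqref{ml}--\eqref{cross},
\[
\mathcal L'+c_0\big(\|r\|^2+\|v\|_{\br}^2+\|\varphi\|_{H^2}^2\big)\lesssim\|f_1\|^2+\|f_2\|_{\br}^2 .
\]
It remains to multiply by $e^{2\lambda t}$, with $\lambda$ small, and to integrate.
\end{proof}

We also require $\lambda\var_*^2\le1/2$. Since $w$ is tangent to $\Gamma$, the $L^2$ energy identity then gives
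\begin{equation}\label{tr}
\|g\|_0\lesssim\|\var^2D_tg+g\|_0\qquad\text{for flat }g .
\end{equation}

\subsection{High-order analysis}

\begin{lemma}\label{L3}
For every even $N\ge2$ there is $\delta_N>0$ such that, if $\delta\le\delta_N$,
\begin{equation}\label{tame}
\|(r,\nabla^{\le2}\psi)\|_N+\|v\|_{N-1}\lesssim\|F\|_N+\|W\|_{N+l}\|F\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\#\beta$ be the number of spatial letters in the word $Z^\beta$. Put $E_{-1}=I_{-1}=0$ and
\begin{align*}
E_j&=\sum_{|\beta|\le N,\ \#\beta\le j}\|(Z^\beta r,\sqrt{\br}\,Z^\beta v,\nabla^{\le2}Z^\beta\psi)\|_0,\\
I_j&=\sum_{|\beta|\le N-1,\ \#\beta\le j}\|(\sqrt{\br}\,\nabla Z^\beta r,Z^\beta v,\br\nabla Z^\beta v)\|_0 .
\end{align*}
Let $\mathcal Y$ be the sum of $E_N$, $I_N$ and the left side of \eqref{tame}. Let $\hat Y=(r,v,\nabla^{\le2}\psi)$ and
\[
\cR=\|F\|_N+\delta\mathcal Y+\|W\|_{N+l}\|\hat Y\|_0 .
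\]

We first explain how terms with a small coefficient are handled. Each of them has the form $(\Lambda_1\fa)(\Lambda_2\hat Y)$, where the derivatives $\Lambda_1,\Lambda_2$ have total weight at most $N+2$. If $\Lambda_2$ has weight at most $N-2$, the term is $O(\cR)$ by \eqref{prod}. Otherwise $|\Lambda_1\fa|\lesssim\delta$, and it suffices to check that $\Lambda_2\hat Y$, with the power of $\br$ at hand, is controlled by $\mathcal Y$. Derivatives of $\fI r$ involve only time derivatives of $r$, and are $O(\cR)$ in the same way. The terms containing $\ell$ and $m$ are $O(E_0)$ in the norm $\|\cdot\|_N$.

\emph{Step 1: tangential derivatives.} Let $|\beta|\le N$ and $\#\beta\le j$. The function $Z^\beta\psi$ has no jumps of order $0$ or $1$, so Lemma \ref{L2} applies to $Z^\beta Y$. We list the commutators.

Since $w\cdot\nabla=\sum\fa Z$, the operator $[Z^\beta,D_t]$ is a sum of words of length at most $N$ with small coefficients. Since $Z\br/\br$ is smooth, commuting $Z^\beta$ with $\dv(\br K\,\cdot)$, $\nabla(\kappa\,\cdot)$, $\nabla$ and $\Delta$ produces only bounded multiples of
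\[
\br\nabla Z^{\gamma}v,\ Z^{\gamma}v;\qquad \nabla Z^{\gamma}r,\ Z^{\gamma}r,\ \nabla Z^{\gamma}\psi;\qquad \nabla^{\le2}Z^{\gamma}\psi,\qquad\quad |\gamma|\le N-1,
\]
in the first, second and third equation respectively. The background does not depend on time. Hence each such term either has a small coefficient or has $\#\gamma\le j-1$. The terms containing $\ell$ and $m$ commute with $\partial_t$. For $j\ge1$ their commutators are $O(E_0)$, by integration by parts. The second equation is measured with the factor $\sqrt{\br}$, and so
\begin{equation}\label{Ej}
E_j\lesssim E_{j-1}+I_{j-1}+\cR .
\end{equation}

\emph{Step 2: degenerate gradients.} Let $|\beta|\le N-1$ and $\#\beta\le j$. The word $\partial_tZ^\beta$ is counted in $E_j$. Applying $Z^\beta$ to the first two equations therefore gives
\[
\|\dv(\br Z^\beta v)\|_0+\|\sqrt{\br}\,\nabla Z^\beta r\|_0\lesssim E_j+I_{j-1}+\cR .
\]
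Next, $\varpi=\br\curl v$ satisfies
\[
\var^2D_t\varpi+\varpi=\br\curl f_2+\fa\,\br\nabla v+\fa v+\fI r .
\]
The operator $\br\nabla$ is a combination of the fields $Z$. Thus \eqref{tr}, applied to $Z^\beta\varpi$, gives $\|Z^\beta\varpi\|_0\lesssim\cR$, and so $\|\br\curl Z^\beta v\|_0\lesssim I_{j-1}+\cR$. Lemma \ref{dc} yields
\begin{equation}\label{Ij}
I_j\lesssim E_j+I_{j-1}+\cR .
\end{equation}
Induction on $j$ in \eqref{Ej}--\eqref{Ij} gives $E_N+I_N\lesssim\cR$.

\emph{Step 3: normal derivatives.} Let $\mathcal N_i$ be the part of the left side of \eqref{tame} formed by the derivatives $\nabla^{i'}Z^\beta$ with $i'\le i$. We know that $\mathcal N_0\lesssim\cR$. We claim that $\mathcal N_i\lesssim\mathcal N_{i-1}+\cR$ for $i\ge1$. It suffices to treat $\Lambda=\partial_s^iZ^\beta$ in collar coordinates $(y',s)$. We estimate the unknowns in the following order.

(a) Solve the second equation for $\partial_sr$ and apply $\partial_s^{i-1}Z^\beta$, which has weight at most $N-2$. The derivatives of $v$ that occur have weight at most $N-1$ and contain at most $i-1$ normal derivatives. This bounds $\Lambda r$.

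(b) The functions $\Lambda\partial_t\psi$, $\Lambda\nabla^{\le1}\psi$ and $\Lambda\partial_{y'}\nabla\psi$ are controlled by $\mathcal N_{i-1}$, as one sees by moving one $\partial_s$ from $\Lambda$ onto $\psi$. The third equation and (a) then bound $\Lambda\partial_s^2\psi$ on both sides of $\Gamma$.

(c) Now let $\Lambda$ have weight at most $N-1$. For a spatial field $Z=\sum z_k\partial_k$, the component $v_Z=\sum z_kv_k$ satisfies
\[
\var^2D_tv_Z+v_Z=-Z(\kappa r-\mu\psi)+\textstyle\sum z_kf_{2,k}+\fa v+\fI r .
\]
The derivative $\Lambda Zr$ was bounded in (a). The commutator $[\Lambda,D_t]$ has small coefficients and weight at most $N-1$. So \eqref{tr} bounds $\Lambda$ applied to the tangential components of $v$.

(d) Let $\mathfrak j\,dy'ds$ be the volume element and $v^\perp=\mathfrak j\,(\br/s)\,Kv\cdot\nabla s$. The first equation has the form $\partial_s(sv^\perp)=g$. Here $g$ consists of smooth multiples of $f_1$, of $D_tr$ and of the zero-order terms, and of terms $s\,\partial_{y'}(\mathfrak b\cdot Kv)$ with fixed smooth $\mathfrak b$. We have $\partial_s^i\circ s=(s\partial_s+i)\partial_s^{i-1}$. Hence $\Lambda\circ s\partial_{y'}$ has at most the weight of $\Lambda$ and contains only $i-1$ normal derivatives. Together with (a), this bounds $\Lambda g$. Finally,
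\[
v^\perp(y',s)=\int_0^1g(y',\tau s)\,d\tau,\qquad\text{so}\qquad \|\Lambda v^\perp\|_0\lesssim\int_0^1\tau^{i-1/2}d\tau\ \|\Lambda g\|_0 .
\]
Since $K=I+\fa$, this bounds the normal component of $v$ and proves the claim.

We conclude that $\mathcal Y\lesssim\cR$, and we absorb $\delta\mathcal Y$. For $N=2$ the last term of $\cR$ is absorbed too, after increasing $l$ in the smallness assumption. This gives $\|\hat Y\|_0\lesssim\|F\|_2$, and \eqref{tame} follows.
\end{proof}

\subsection{Global existence}

\begin{lemma}\label{L4}
Let $N\ge2$ be even. Let $W$ be smooth, with $\delta$ small depending on $N$, and let $F$ be smooth and flat. Then \eqref{LY} has a flat solution on $\mathbb R_+$ satisfying \eqref{tame}.
\end{lemma}

\begin{proof}
Lemmas \ref{L2} and \ref{L3} use only the form \eqref{lin}. The case $\var=0$ therefore follows from the case $\var>0$ by a weak limit with fixed coefficients. So let $\var>0$, and work on a bounded interval $(0,t_1)$.

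Let $\sL^0$ be obtained from $\sL$ by deleting $\mu\nabla\psi$ and all integral terms, and by adding $r$ to the first equation. Lemma \ref{L2} holds for $\sL^0$, for $\lambda$ small: test the first two equations with $\kappa r$ and $\br Kv$, and then use the third. The proof of Lemma \ref{L3} applies to $\sL^0$ without change.

To solve the first two equations of $\sL^0Y=(F,0)$, consider
\[
\mathsf M=\{(y,z)\in\overline\Omega\times\mathbb C:\ |z|^2=\br(y)\}.
\]
Since $\nabla\br\neq0$ on $\Gamma$, this is a smooth compact manifold without boundary. The vector fields
\[
\mathsf V_j=z\,\partial_j+(\partial_j\br)\,\partial_{\bar z},\qquad w\cdot\nabla+\frac{w\cdot\nabla\br}{2\br}(z\partial_z+\bar z\partial_{\bar z})
\]
are smooth and tangent to $\mathsf M$, and the last one lifts $D_t$. For functions of $y$,
\[
\mathsf V_jr=z\,\partial_jr,\qquad \sum_j\overline{\mathsf V}_j(zv_j)=\dv(\br v).
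\]
Multiply the second equation by $z$ and put $\mathsf v=zv$. We obtain a system on $\mathsf M$ with smooth coefficients and principal part
\[
D_tr+\sum_{j,k}K_{jk}\overline{\mathsf V}_j\mathsf v_k,\qquad \var^2D_t\mathsf v_j+\kappa\mathsf V_jr .
\]
Multiplication by $\operatorname{diag}(\kappa,K)$ makes it symmetric hyperbolic. It therefore has a unique smooth flat solution \cite{Ta}. By uniqueness, $r$ is invariant under rotations of $z$, and $\mathsf v(y,e^{i\theta}z)=e^{i\theta}\mathsf v(y,z)$. Near $\Gamma$, $(y',z)$ are coordinates on $\mathsf M$, and for real $z$ the function $r$ is even and $\mathsf v$ is odd. A smooth even function is a smooth function of the square of its variable \cite{Wh}. Hence $r$ and $v=\mathsf v/z$ are smooth functions of $(t,y',\br)$, that is, they are smooth on $\overline\Omega$. We take their real parts.

The equation for $\psi$ is now a uniformly parabolic transmission problem, with smooth coefficients and flat, piecewise smooth data. Its solution is piecewise smooth \cite{LSU}. Thus $\sL^0$ is invertible on smooth flat functions.

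Let $\mathcal K=(\sL^0-\sL)(\sL^0)^{-1}$. In this paragraph constants may depend on $\var$, $t_1$, $W$ and $F$. For $Y=(\sL^0)^{-1}F$, the energy inequalities give
\[
\|\mathcal KF(t)\|^2_{L^2}\le C\big(\|r(t)\|_{L^2}^2+\|\psi(t)\|_{H^1}^2\big)\le C\int_0^t\|F\|_{L^2}^2 .
\]
Hence $\|\mathcal K^jF\|_0\le C^{j+1}/\sqrt{j!}$. By \eqref{tame} for $\sL^0$ at order $N'=2N+10$, we also have $\|\mathcal K^jF\|_{N'}\le C^{j+1}$. By interpolation, $\sum_j\mathcal K^jF$ converges in $\|\cdot\|_{N'-2}$. So $Y=(\sL^0)^{-1}\sum_j\mathcal K^jF$ solves \eqref{LY}. It is piecewise $H^{N+3}$, which is enough to justify Lemma \ref{L3} at order $N$. By Lemma \ref{L2} it does not depend on $t_1$, and we let $t_1\to\infty$.
\end{proof}

\noindent\underline{\it\textbf{Proof of Theorem \ref{T1}, existence:}}
Fix an even $M\ge\max(2l,2n+2)$, and set $N=20M$ and $n'=N+2l$. Nonzero jump data $(g_0,g_1)$ are removed by subtracting from $\psi$ a cutoff of $(g_0+sg_1)\mathbf 1_\Omega$. Lemmas \ref{L1}, \ref{L4} and \ref{sm} thus provide, for smooth $W$ with $\|W\|_{2l}$ small, an approximate right inverse $R(W)$ of $\cF'(W)$ on smooth flat data. It satisfies
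\begin{equation}\label{NM}
\begin{gathered}
\|R(W)g\|_j\lesssim\|g\|_{j+l}+\|W\|_{j+l}\|g\|_l\qquad(j\le N\text{ even}),\\
\|\cF'(W)R(W)g-g\|_0\lesssim\|\cF(W)\|_l\,\|R(W)g\|_l .
\end{gathered}
\end{equation}
Lemma \ref{sm} also gives $\|\cF(W)\|_j\lesssim\|W\|_{j+l}$ and $\|\cF'(W)\dot W\|_0\lesssim\|\dot W\|_l$. The second-order Taylor remainder of $\cF$ is $O(\|\dot W\|_l^2)$ in $\|\cdot\|_0$.

By Borel's lemma there is a smooth $W_1$, supported in $t\le1$, with $\partial_t^jW_1(0)=W^{(j)}$ for all $j$ and $\|W_1\|_{n'}\lesssim\cX_0$. By admissibility, $\cF(W_1)$ is flat. With the smoothing operators of Lemma \ref{sm}, define
\[
\dot W_i=-R(W_i)\cF(W_i),\qquad W_{i+1}=W_i+S_{\theta_i}\dot W_i,\qquad \theta_{i+1}=\theta_i^{3/2}.
\]
All $W_i-W_1$ and $\cF(W_i)$ are smooth and flat. We choose $\theta_1$ large, put $\nu=C\theta_1^{5l}\cX_0$, and choose $\alpha$ so that $\nu\le1$. We claim that
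\begin{equation}\label{ind}
\|W_i\|_{N+2l}\le\nu\theta_i^{5l},\qquad \|\cF(W_i)\|_0\le\nu\theta_i^{-5l},
\end{equation}
and that $\|W_i\|_M$ stays small. This is true for $i=1$. Assume it up to step $i$. Since $2l/(N+l)\le1/10$, interpolation gives $\|\cF(W_i)\|_{2l}\lesssim\nu\theta_i^{-4l}$. By \eqref{NM} and a second interpolation,
\[
\|\dot W_i\|_l\lesssim\nu\theta_i^{-4l},\qquad\|\dot W_i\|_N\lesssim\nu\theta_i^{5l},\qquad\|\dot W_i\|_M\lesssim\nu\theta_i^{-3l}.
\]
Summing the last bound gives $\|W_{i+1}\|_M\lesssim\nu\theta_1^{-3l}$, which is small. Moreover
\begin{align*}
\|W_{i+1}\|_{N+2l}&\lesssim\nu\theta_i^{7l},\\
\|\cF(W_{i+1})\|_0&\lesssim\|\cF(W_i)\|_l\|\dot W_i\|_l+\|\dot W_i\|_l^2+\theta_i^{l-N}\|\dot W_i\|_N\lesssim\nu\theta_i^{-8l}.
\end{align*}
Since $\theta_{i+1}^{5l}=\theta_i^{15l/2}$, this proves \eqref{ind} at step $i+1$ when $\theta_1$ is large.

Thus $W_i$ converges in $\|\cdot\|_M$ to a solution of $\cF(W)=0$ with the given datum, and $\|W\|_M\lesssim\cX_0$. Sobolev's embedding in time and the bound $|c(t)|\lesssim\|W(t)\|_{H^n}$ give \eqref{decay}. \qed

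\subsection{Uniqueness}

We use a relative energy, as in \cite{LT}. Let $(\rho,u,\phi)$ be the solution just constructed. Let $(\rho_1,u_1,\phi_1)$ be any solution on $[0,t_1]$ with the same datum, such that $\rho_1$ and $u_1$ are Lipschitz, $\rho_1$ has bounded support, and $\phi_1\in C([0,t_1];H^1)$.

Extend $h(\rho)$ and $u$ from $\Omega(t)$ to functions $H$ and $\tilde u$ that are bounded in $C^2$. Because $\nabla\rho\neq0$ on the boundary, we can arrange that $H\le-c_0\min\{1,\operatorname{dist}(x,\Omega(t))\}$ outside $\Omega(t)$. The residuals
\[
R_1=\partial_tH+\tilde u\cdot\nabla H+P'(\rho)\dv\tilde u,\qquad R_2=\var^2(\partial_t\tilde u+\tilde u\cdot\nabla\tilde u)+\tilde u+\nabla(H-\mu\phi)
\]
are bounded, Lipschitz in $x$, and zero in $\Omega(t)$. Hence they are $O(H_-)$, where $H_-=\max(-H,0)$. With $z=u_1-\tilde u$, let
\[
\mathcal H=\int\Big(\frac{\var^2}2\rho_1|z|^2+\int_0^{\rho_1}\!h-H\rho_1+P(\rho)\Big)\ \gtrsim\ \int\Big(\var^2\rho_1|z|^2+(\rho_1-\rho)^2+\rho_1H_-\Big).
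\]
The equations give
\begin{align*}
\mathcal H'+\int\rho_1|z|^2={}&\int\rho_1z\cdot\big(\mu\nabla(\phi_1-\phi)-R_2-\var^2z\cdot\nabla\tilde u\big)-\int\rho_1R_1\\
&-\int\big(P(\rho_1)-P(\rho)-P'(\rho)(\rho_1-\rho)\big)\dv\tilde u .
\end{align*}
So $\mathcal H'\lesssim\mathcal H+\|\nabla(\phi_1-\phi)\|_{L^2}^2$. The chemical equation gives $\int_0^t\|\phi_1-\phi\|_{H^1}^2\lesssim\int_0^t\mathcal H$. By Gr\"onwall's lemma $\mathcal H=0$. Then $\rho_1=\rho$, $\phi_1=\phi$ and $\rho_1z=0$, which completes the proof of Theorem \ref{T1}. \qed

\section{Stable aggregates and networks}\label{s4}

The notation of this section is independent of Section \ref{s3}. Under \eqref{quad}, we normalize $\cQ(r)=\int(r^2-\chi r\,Gr)$ and look for steady states in the form
\begin{equation}\label{EL}
\br=f_+,\qquad f=\chi G\br-C_0,\qquad C_0\in\mathbb R .
\end{equation}
Positive multiples of a solution are solutions with the same form $\cQ$. The value of the mass is therefore irrelevant.

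\subsection{Aggregates}

\noindent\underline{\it\textbf{Proof of Theorem \ref{T2}:}}
Let $\mathsf H=b-\Delta-\chi\mathbf 1_{B_R}$. On functions of the form $g(|x|)x_1/|x|$, the bottom of its spectrum depends continuously on $R$. It tends to $b$ as $R\to0$ and to $b-\chi<0$ as $R\to\infty$. Choose $R$ so that it equals zero. It is then a simple eigenvalue, with an exponentially decaying profile $g>0$.

Put $\varphi(x)=\int_{|x|}^\infty g$, $C_0=\int_R^\infty g>0$ and $\br=(\varphi-C_0)_+$. The gradient of $(b-\Delta)\varphi-\chi\br$ is $\mathsf H\nabla\varphi=0$, so \eqref{EL} holds. In $B_R$ we have $\Delta\br+(\chi-b)\br=bC_0$, and $g(R)>0$. Hence $\br$ defines a pattern.

On spherical harmonics of degree one, $\mathsf H\ge0$ with kernel spanned by the $\partial_i\varphi$. On higher degrees, $\mathsf H$ is positive because the centrifugal term is larger. The regular radial solution of $\mathsf H\zeta=0$ equals $\br-bC_0/(\chi-b)$ in $B_R$. It is strictly decreasing there, hence positive at the origin by the equation, and it is negative on $\partial B_R$. Outside $B_R$ it solves $\Delta\zeta=b\zeta$, so it stays negative and decreasing. It thus has exactly one zero and is not in $L^2$. By Sturm's oscillation theorem, $\mathsf H$ has exactly one negative radial eigenvalue and no radial kernel.

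The operators $\mathbf 1_{B_R}G\mathbf 1_{B_R}$ and $G^{1/2}\mathbf 1_{B_R}G^{1/2}$ have the same nonzero eigenvalues. So $\cQ$, like $\mathsf H$, has index $1$ and nullity $d$. By \eqref{EL}, its bilinear form satisfies $\cQ(\br,r)=-C_0\int r$. Hence $\cQ(\br)<0$, and the functions of mean zero form the $\cQ$-orthogonal complement of $\br$. On this complement $\cQ$ is nonnegative and vanishes only on its kernel. This is \eqref{S}. \qed

\subsection{Networks}

After rescaling space, $k=1$ and $\chi=b+1+\sigma$, where $\sigma\downarrow0$ and the rescaled $b$ tends to a positive limit. We write $\mathbb T=\mathbb T_1$, denote averages over $\mathbb T$ by $\langle\cdot\rangle$, and normalize $\langle\rho\rangle=1$. Let $E$ be the span of the six functions $\cos(k_j\cdot x)$, $\sin(k_j\cdot x)$, and let $\Pi$ be the orthogonal projection onto $E$. Set
\[
\rho_*=1+\tfrac23\sum_j\cos(k_j\cdot x)=\tfrac13\big|1+e^{ik_1\cdot x}+e^{-ik_2\cdot x}\big|^2 .
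\]
This function vanishes only at the two points $\pm p$, where $k_j\cdot p\equiv2\pi/3$ for all $j$. At these points $\nabla^2\rho_*=\frac12I$.

\begin{lemma}\label{trig}
If $\zeta\in E$ and $\zeta\ge-1$, then $\langle\zeta^2\rangle\le2/3$. Equality holds only if $1+\zeta$ is a translate of $\rho_*$.
\end{lemma}

\begin{proof}
Write $-\zeta=\sum A_j\cos\beta_j$ with $A_1,A_2\ge A_3\ge0$. As $x$ varies, the phases $\beta_j$ take all values modulo $2\pi$ with a fixed sum $B\in[-\pi,\pi]$. Let $S=\sum A_j^2=2\langle\zeta^2\rangle$.

If $A_1A_2\ge A_3(A_1+A_2)$, the choice $\beta=(0,0,B)$ gives $1\ge(A_1+A_2-A_3)^2\ge S$.

Otherwise the numbers $1/A_j$ are the sides of a nondegenerate triangle. Let $\gamma_j$ be the opposite angles, and put $t_j=A_1A_2A_3/A_j^2$. The choice $\beta_j=B\gamma_j/\pi$ and the law of cosines give
\[
1\ge\sum A_j\cos\gamma_j=\tfrac12\sum t_j,\qquad\text{while}\qquad \Big(\sum t_j\Big)^2\ge3(t_1t_2+t_2t_3+t_3t_1)=3S .
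\]
So $S\le4/3$. Equality forces $A_j=2/3$ for all $j$ and $|B|=\pi$.
\end{proof}

\noindent\underline{\it\textbf{Proof of Theorem \ref{T3}:}}
The energy is a positive multiple of $\sum_\xi\big(1-\frac{\chi}{b+|\xi|^2}\big)|\hat\rho(\xi)|^2$. Only finitely many of the multipliers are negative, and $|\hat\rho(\xi)|\le1$. Hence minimizers exist. It suffices to show that every sequence of minimizers $\br$ with $\sigma\to0$ has a subsequence along which the conclusions hold.

\emph{Step 1: the limit profile.} The dual vectors other than $0$ and $\pm k_j$ have length at least $\sqrt3$. Comparing the energies of $\br$ and $\rho_*$ gives
\[
\|\br-1-\Pi\br\|_{L^2}^2\le C\sigma\big(\|\Pi\br\|_{L^2}^2-\|\Pi\rho_*\|_{L^2}^2\big).
\]
So the bracket is nonnegative and the left side tends to zero. By Lemma \ref{trig}, $\br\to\rho_*$ in $L^2$ after extraction and translation. The Euler-Lagrange equation is \eqref{EL}. Since $(b+1)G\rho_*=\rho_*+1/b$, we get $f\to\rho_*$ in $H^2$. Then $\br\to\rho_*$ in a H\"older space, and $f\to\rho_*$ in $C^2$ by Schauder's estimates. In particular $f$ is uniformly convex near $\pm p$, and $\{f\le0\}$ is the union $H$ of two convex sets $H_\pm$, possibly empty, that shrink to $\pm p$.

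\emph{Step 2: the lacunae.} With $f_-=f_+-f$, equation \eqref{EL} becomes
\[
-\Delta f-(1+\sigma)f=\chi f_--bC_0 .
\]
Test it with $\sum\cos(k_j\cdot x)$ and with $\sum\sin(k_j\cdot x)$. At $\pm p$ these functions equal $-3/2$ and $\pm3\sqrt3/2$ respectively. For $m_\pm=\int_{H_\pm}f_-$ we obtain
\[
\tfrac32\chi(m_++m_-)=\sigma|\mathbb T|(1+o(1)),\qquad m_+-m_-=o(\sigma).
\]
So both sets have nonempty interior. They are strictly convex, and $\nabla f\ne0$ on $\Gamma=\partial H$. Define $R$ by
\begin{equation}\label{R}
\sigma|\mathbb T|=\tfrac{3\pi}8\chi R^4,\qquad\text{so that}\qquad m_\pm=\tfrac\pi8R^4(1+o(1)).
\end{equation}
If $p_\pm$ is the minimum point of $f$ in $H_\pm$, then $f=f(p_\pm)+(\frac14+o(1))|x-p_\pm|^2$ on $H_\pm$. Since $\int_{B_R}\frac14(R^2-|x|^2)=\frac\pi8R^4$, the set $H_\pm$ lies between two discs centered at $p_\pm$ with radii $R(1+o(1))$.

The curve $\Gamma$ is $C^{2,1/2}$. The function $\partial_if$ solves $(b-\Delta-\chi\mathbf 1_\Omega)\partial_if=0$ with no jumps across $\Gamma$. If $\Gamma$ is $C^{j,1/2}$, Schauder's estimates for transmission problems show that $\nabla f$ is $C^{j,1/2}$ up to $\Gamma$ on each side. Then $\Gamma$ is $C^{j+1,1/2}$. By induction, $\br$ defines a pattern.

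\emph{Step 3: nondegeneracy.} By minimality, $\cQ\ge0$ on functions of mean zero in $C_c(\Omega)$, and by density on those in $L^2(\Omega)$. The null space contains the independent functions $\partial_1\br$ and $\partial_2\br$. Suppose that its dimension is at least three along a subsequence.

A null vector has the form $r=\psi\mathbf 1_\Omega$ with $\psi=\chi Gr+\text{const}$. Thus
\begin{equation}\label{null}
-\Delta\psi-(1+\sigma)\psi=-\chi\psi\mathbf 1_H+\text{const},\qquad\int_{\mathbb T}\psi=\int_H\psi .
\end{equation}
Let $\zeta=\Pi\psi$. The operator in \eqref{null} is uniformly invertible on the orthogonal complement of $E$ and the constants. Hence $\|\psi-\zeta\|_{L^\infty}\lesssim\|\psi\|_{L^2(H)}\lesssim R\|\psi\|_{L^\infty(H)}$, and so
\begin{equation}\label{pz}
\|\psi-\zeta\|_{L^\infty}\lesssim R\,\|\zeta\|_{L^\infty(H)} .
\end{equation}
In particular the map $r\mapsto\zeta$ is injective. We can therefore choose $r$ so that $\langle\zeta^2\rangle=1$ and $\zeta$ is orthogonal to $\partial_1\rho_*$ and $\partial_2\rho_*$.

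Testing \eqref{null} with $\zeta$ gives $\sigma|\mathbb T|=\chi\int_H\psi\zeta$. Let $\zeta_\pm$ be the average of $\zeta$ over $H_\pm$. By Step 2,
\[
\int_{H_\pm}\zeta^2=|H_\pm|\zeta_\pm^2+\frac{\pi R^4}4|\nabla\zeta(\pm p)|^2+o(R^4).
\]
By \eqref{pz}, $\int_H(\psi-\zeta)\zeta=O\big(R^3(\zeta_+^2+\zeta_-^2+R^2)\big)$. Using \eqref{R}, we arrive at
\[
\frac32\ \ge\ \sum_\pm\Big(\frac{\zeta_\pm^2}{R^2}+|\nabla\zeta(\pm p)|^2\Big)+o(1).
\]
Since $E$ is finite-dimensional, we may pass to a limit $\zeta=\sum\big(\alpha_j\cos(k_j\cdot x)+\beta_j\sin(k_j\cdot x)\big)$. It satisfies $\zeta(\pm p)=0$, that is, $\sum\alpha_j=\sum\beta_j=0$. Orthogonality to $\nabla\rho_*$ means $\sum\beta_jk_j=0$, so $\beta=0$ and $\sum\alpha_j^2=2$. Since $k_i\cdot k_j=-1/2$ for $i\ne j$,
\[
\frac32\ge\sum_\pm|\nabla\zeta(\pm p)|^2=\frac32\Big|\sum\alpha_jk_j\Big|^2=\frac94\sum\alpha_j^2=\frac92 .
\]
This contradiction proves \eqref{S}. \qed

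\section{Relaxation limit}\label{s5}

We write $\cF^\var$ for the map $\cF$ of Section \ref{s3}.

\subsection{Quantitative error estimates}

Fix an even $N\ge\max(l,2n+2)$. For $\var=0$, the Taylor coefficients of a solution at $t=0$ are computed recursively. Given $q^{(0)},\dots,q^{(j)}$, one finds $\Psi^{(j)}$ from an elliptic transmission problem, $U^{(j)}$ from Darcy's law, and $q^{(j+1)}$ from the mass equation. Each step is Lipschitz in the previous coefficients and in any source term, with a finite loss of derivatives.

In particular, the datum of $W^0$ has size $O(\cX_0)$ at any prescribed order if $n'$ is large. By Section \ref{s3}, we may then assume $\|W^\var\|_M+\|W^0\|_M\lesssim\cX_0$ with $M$ as large as we wish. Since $\cF^\var(W^\var)=0$,
\[
\|\cF^0(W^\var)\|_{M-l}\lesssim\var\cX_0 .
\]

Let $\dot W=W^\var-W^0$. Let $\dot W_{\rm in}$ be its Taylor polynomial of degree $N+l$ at $t=0$, multiplied by a cutoff in time. The Lipschitz property above gives $\|\dot W_{\rm in}\|_{N+2l}\lesssim\var\cX_0$ for $M$ large. Taylor's formula and Lemma \ref{sm} then give
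\[
\|(\cF^0)'(W^0)(\dot W-\dot W_{\rm in})\|_{N+l}\lesssim\var\cX_0+\|\dot W\|_l\|\dot W\|_{N+2l}.
\]
Because $\cF^0(W^0)=0$, the error $\mathsf e$ in Lemma \ref{L1} vanishes. Lemma \ref{L3}, applied to the good unknown of $\dot W-\dot W_{\rm in}$, yields
\[
\|\dot W\|_N\lesssim\var\cX_0+\cX_0\|\dot W\|_l .
\]
We absorb the last term. Sobolev's embedding in time and integration of $c^\var-c^0$ give the estimate of Theorem \ref{T4}.

\subsection{Construction of prepared data}

Given $q_0$, solve $\cF^\var(W)=0$ with $q|_{t=0}=q_0$ in formal power series in $(t,\var)$. The recursion above determines the coefficients, one power of $\var$ at a time. Truncate the series at degree $8n'$ in each variable and call the result $\tilde W$. Put $\alpha_0=\|q_0\|_{H^{n''}}$. All bounds below hold in Sobolev spaces of any prescribed order, if $n''$ is large and $\alpha_0$ is small.

The coefficients of $\tilde W$ are $O(\alpha_0)$, and $\partial_t^j\cF^\var(\tilde W)(0)=O(\alpha_0\var^{8n'})$ for $j\le2n'$. Computing one time derivative from \eqref{E} costs at most a factor $C\var^{-2}$. Hence, for $j\le2n'$, the formal derivatives generated by the datum $\tilde W(0)$ differ from $\partial_t^j\tilde W(0)$ by $O(\alpha_0\var^{4n'})$.

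By Remark \ref{comp}, we can restore the compatibility conditions of order $j\le2n'$ by changing $\Psi_0$ on the vacuum side by $O(\alpha_0\var^{4n'})$. This changes $\cX_0$ by $O(\alpha_0)$. The remaining conditions prescribe normal derivatives of order greater than $4n'$. By Borel's lemma they can be met with a further change that is arbitrarily small in $H^{3n'}$, and so has an arbitrarily small effect on $\cX_0$. The resulting datum is admissible, and $\cX_0\lesssim\alpha_0$ uniformly in $\var$. This completes the proof of Theorem \ref{T4}. \qed

\section{Appendix}\label{s6}

\subsection{Functional spaces}

Let $s\in C^\infty(\mathbb D)$ be positive in $\Omega$, negative outside $\overline\Omega$, equal to the signed distance near $\Gamma$, and locally constant outside a collar. The letters $Z$ are
\[
\partial_t,\qquad s\,\partial_i,\qquad (\partial_is)\partial_j-(\partial_js)\partial_i .
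\]
The spatial ones generate all smooth vector fields tangent to $\Gamma$. A product of $|\beta|$ letters is written $Z^\beta$.

The norm $\|\cdot\|_N$ of Section \ref{s3} is taken over $\mathbb R_+\times\Omega$ or $\mathbb R_+\times(\mathbb D\setminus\Gamma)$. Reordering the derivatives gives an equivalent norm. In collar coordinates the letters may be replaced by $\partial_t$, $\partial_{y'}$ and $s\partial_s$. For functions on $\mathbb R_+\times\Gamma$, and for functions of $t$ alone, $\|\cdot\|_N$ is the $H^N$ norm with weight $e^{\lambda t}$.

Three operations lose at most two units of weight: differentiation, the trace on $\Gamma$, and division by $\br$ of a function vanishing on $\Gamma$. The last follows from Hardy's inequality. Also $e^{\lambda t}|f|\lesssim\|f\|_{d+3}$ by Sobolev's embedding.

\subsection{Technical lemmas}

The first lemma is standard for such anisotropic spaces; compare \cite{A}.

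\begin{lemma}\label{sm}
There are operators $S_\theta$, $\theta\ge1$, that map flat functions to smooth flat functions and satisfy
\[
\|S_\theta f\|_{N'}\lesssim\theta^{N'-N}\|f\|_N,\qquad\|f-S_\theta f\|_N\lesssim\theta^{N-N'}\|f\|_{N'}
\]
for even $N\le N'$ in any prescribed bounded range. The norms of even index satisfy the usual interpolation inequalities. Let $N\geq2$ be even, and let $\Lambda_1,\Lambda_2$ be derivatives of weights $i,j$ with $i+j\le N+2$ and $j\le N-2$. Then
\begin{equation}\label{prod}
\|\Lambda_1g\,\Lambda_2f\|_0\lesssim\|g\|_l\|f\|_{N-2}+\|g\|_{N+l}\|f\|_0 .
\end{equation}
Finally, $\|fg\|_N\lesssim\|f\|_l\|g\|_{N+l}+\|f\|_{N+l}\|g\|_l$. If $\Theta$ is smooth, $\Theta(0)=0$ and $\|f\|_l\le1$, then $\|\Theta(f)\|_N\lesssim\|f\|_{N+l}$.
\end{lemma}

\begin{proof}
Take $\varkappa\in C_c^\infty(0,\infty)$, supported near $0$, with integral $1$ and sufficiently many vanishing moments. We use a partition of unity. Away from $\Gamma$ we mollify at scale $1/\theta$. In a collar chart on the side $s>0$, we put
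\[
S_\theta f=\int f\Big(t-\frac{\tau_0}\theta,\ y'-\frac{\tau'}\theta,\ e^{\tau_d/\theta}s+\frac{\tau_{d+1}}{\theta^2}\Big)\prod_{k=0}^{d+1}\varkappa(\tau_k)\,d\tau,
\]
and we proceed symmetrically for $s<0$. This is a product of averages along the flows of $\partial_t$, $\partial_{y'}$, $s\partial_s$ and $\partial_s$.

Only two commutations are nontrivial. Passing $\partial_s$ through the dilation average multiplies its kernel by $e^{\tau/\theta}$. The commutator of $s\partial_s$ with the translation average is the translation average with kernel $(\tau\varkappa)'$, whose moments vanish, including the zeroth.

For the first estimate, leave derivatives of total weight $N$ on $f$, taking normal derivatives first; this is possible because $N$ is even. Each remaining $\partial_s$ costs $\theta^2$, and each remaining $Z$ costs $\theta$. The second estimate follows from Taylor's formula along each flow.

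Interpolation follows by optimizing in $\theta$. It holds for flat functions on any interval $(0,t_1)$, since $S_\theta$ uses only the past. For general functions on $\mathbb R_+$, reverse the sign of $\tau_0$.

For \eqref{prod}, round $j$ up to an even number $j'\le N-2$. By Sobolev's embedding the left side is at most $C\|g\|_{l+N-2-j'}\|f\|_{j'}$, and we interpolate both factors. The last two bounds follow in the same way from the Leibniz and chain rules.
\end{proof}

\begin{lemma}\label{dc}
For every vector field $v\in H^1(\Omega)$,
\[
\|v\|_{L^2}+\|\br\nabla v\|_{L^2}\lesssim\|\dv(\br v)\|_{L^2}+\|\br\curl v\|_{L^2}+\|\sqrt{\br}\,v\|_{L^2},
\]
where $\curl v=(\partial_iv_j-\partial_jv_i)_{i,j}$.
\end{lemma}

\begin{proof}
Let $\mathsf r$ denote terms bounded by $C\int\br\,(|v|^2+|v||\curl v|)$. Two integrations by parts give
\[
\int\dv(\br v)\,v\cdot\nabla\br=-\sum_{i,j}\int\br\,\partial_j\br\;v_i\,\partial_jv_i+\mathsf r=\frac12\int|\nabla\br|^2|v|^2+\mathsf r .
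\]
Since $|\nabla\br|^2+\br$ is bounded below on $\Omega$, this controls $\|v\|_{L^2}$. Since $\br v\in H_0^1(\Omega)$, we also have $\|\nabla(\br v)\|_{L^2}\lesssim\|\dv(\br v)\|_{L^2}+\|\curl(\br v)\|_{L^2}$. This controls $\|\br\nabla v\|_{L^2}$.
\end{proof}

\end{document}
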